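\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\Hk}{\mathrm{Hk}}\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\flip}{\mathrm{flip}}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathscr H}\newcommand{\sL}{\mathscr L}
\newcommand{\ov}{\overline}\newcommand{\ha}{\tfrac12}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
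\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Shtukas and the determinant of the Selmer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2$ of square-free level over a function field of odd characteristic. Yun and Zhang computed the self-intersection numbers of its Heegner--Drinfeld classes. We compute the classes themselves. We prove
\begin{enumerate}
\item the K\"unneth decomposition that they predicted for the cohomology of the moduli of Shtukas;
\item that the classes, for all numbers of legs together, form the Frobenius-twisted supertrace of a Clifford algebra.
\end{enumerate}
In particular, the first nonzero class spans the determinant of the Selmer group, in every rank. We also obtain a Gross--Zagier formula for the individual factors of the $L$-function. The conjecture of Yun and Zhang on the leading class is false as stated. Its corrected form is equivalent to the semisimplicity of Frobenius at the center. We prove this when the order of vanishing is at most three, and it remains open in general.
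\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $X$ be a smooth projective geometrically connected curve over $k=\mathbb F_q$, with $q$ odd, and let $F=k(X)$. Let $\pi$ be a cuspidal automorphic representation of $G=\mathrm{PGL}_2$ over $F$. We suppose that $\pi$ is unramified outside a finite set $\Sigma$, and is an unramified twist of the Steinberg representation at each point of $\Sigma$. Let $\nu:X'\to X$ be a smooth geometrically connected double cover whose ramification locus $R$ does not meet $\Sigma$. Write $F'$ for its function field, $\sigma$ for its involution and $\eta$ for its quadratic character. Let $\Sigma_\infty\subset\Sigma$ be the set of inert places.

For $r\equiv\#\Sigma_\infty \bmod 2$, Yun and Zhang \cite{YZ2} define a smooth Deligne--Mumford stack of dimension $2r$ over $\ov k$,
\[
\Pi:\Sht^r_G(\Sigma;\xi)\longrightarrow \ov X^r .
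\]
Here $\xi$ is a choice of one geometric point of $X'$ above each point of $\Sigma_\infty$. On its base change $\Sht'^r$ to $\ov X'^r$ they construct Heegner--Drinfeld cycles. These depend on a vector of signs $\underline\mu\in\{\pm1\}^r$ and on data at $\Sigma$. We fix $\xi$ and the data at $\Sigma$ throughout.

Let $V_r$ be the generalized Hecke eigenspace of $\pi$ in $H^{2r}_c(\Sht'^r,\Ql)$, and let $Z_r^{\underline\mu}\in V_r$ be the component of the Heegner--Drinfeld class. By \cite[Theorem 1.2]{YZ2},
\begin{equation}\label{YZ}
\big(Z_r^{\underline\mu},Z_r^{\underline\mu}\big)=\frac{C_\pi}{(-\log q)^{r}}\,\sL^{(r)}(\pi_{F'},\ha),
\qquad C_\pi=\frac{q^{2-2g+\deg R/2-\deg\Sigma}}{2L(\pi,\mathrm{Ad},1)},
\end{equation}
where $g$ is the genus of $X$ and $\sL$ is the normalized $L$-function. In \cite[\S1.3]{YZ2} they ask what the space $V_r$ and the vector $Z^{\underline\mu}_r$ are. This paper answers both questions.

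\subsubsection{The Selmer group}
Let $\rho$ be the rank two local system on $U=X-\Sigma$ attached to $\pi$ by Drinfeld, with $\det\rho=\Ql(-1)$, and let $j:U\hookrightarrow X$. We assume that
\[
\text{\it $\nu^*\rho$ is geometrically irreducible.}
\]
This is automatic if $\Sigma\ne\varnothing$, because inertia at $\Sigma$ acts unipotently and nontrivially. Put
\[
W=H^1(\ov X',\nu^*j_*\rho),\qquad \phi=q^{-1}\Fr,\qquad \Sel=\ker(\phi-1\mid W),\qquad s=\dim\Sel .
\]
The cup product $\langle\ ,\ \rangle$ on $W$ is symmetric and nondegenerate, and $\phi,\sigma$ are commuting isometries. We have
\begin{equation}\label{L}
\sL(\pi_{F'},u+\ha)=\det\big(q^{u/2}-q^{-u/2}\phi\mid W\big).
\end{equation}
Thus $r_{\rm an}=\ord_{u=1/2}L(\pi_{F'},u)$ is the dimension of the generalized $1$-eigenspace of $\phi$, and $s\le r_{\rm an}$.

\subsubsection{The cohomology of the moduli of Shtukas}
Our first theorem is the formula expected in \cite[(1.9)]{YZ2}, over the geometric point $\xi$. We omit the two one-dimensional factors that appear there.

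\begin{theorem}\label{th:coh}
The $\pi$-part of $R^i\Pi_!\Ql$ vanishes for $i\ne r$, and on the whole of $\ov X^r$ there is an isomorphism
\[
(R^r\Pi_!\Ql)_\pi\cong (j_*\rho)^{\boxtimes r}.
\]
It is unique up to a scalar, and it induces $V_r\cong W^{\otimes r}$.
\end{theorem}

\subsubsection{The Heegner--Drinfeld classes}
Write $Z_r$ for the class with $\underline\mu=(1,\dots,1)$. By \cite[Corollary 4.13]{YZ2}, $Z_r^{\underline\mu}$ is obtained from $Z_r$ by applying $\sigma$ to each tensor factor with $\mu_i=-1$.

Let $B(w,w')=\langle w,\sigma w'\rangle$. Let $C(W)$ be the Clifford algebra with relations $ww'+w'w=2B(w,w')$. Up to a scalar, there is one nonzero functional $\int:C(W)\to\Ql$ that kills all products of fewer than $\dim W$ vectors. Writing $\phi^{-1}$ as a product of reflections gives a homogeneous unit $\gamma\in C(W)$ with $\gamma w=(-1)^{|\gamma|}\phi^{-1}(w)\gamma$ for $w\in W$.

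\begin{theorem}[Main result]\label{th:main}
The scalars in Theorem \ref{th:coh} can be chosen so that, for all $r\equiv\#\Sigma_\infty\bmod2$,
\[
B^{\otimes r}(Z_r,\,w_1\otimes\dots\otimes w_r)=\int w_1\cdots w_r\,\gamma .
\]
Moreover $s\equiv\#\Sigma_\infty\bmod 2$, and
\begin{enumerate}
\item $Z_r=0$ for $r<s$;
\item $Z_s$ is a basis of the line $\wedge^s\Sel\subset W^{\otimes s}$;
\item if $W\neq0$ and $r>s$, then $Z_r$ is nonzero and is not alternating.
\end{enumerate}
\end{theorem}

\subsubsection{The conjecture of Yun and Zhang}
Conjecture 1.6 of \cite{YZ2} asserts that $Z_r^{\underline\mu}\in\wedge^r\Sel$ for $r=r_{\rm an}$ and every $\underline\mu$.

\begin{theorem}\label{th:conj}
Let $r=r_{\rm an}$. Then $Z_r^{\underline\mu}\in\wedge^r\Sel$ if and only if both of the following hold:
\begin{enumerate}
\item[(a)] $s=r_{\rm an}$;
\item[(b)] $\underline\mu$ is constant, or one of $L(\pi,\ha)$ and $L(\pi\otimes\eta,\ha)$ is nonzero.
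\end{enumerate}
Condition {\rm(a)} is equivalent to $(Z_s,Z_s)\ne0$. It holds if $s\le1$, if $r_{\rm an}\le3$, or if both $L$-functions vanish to order at most $2$.
\end{theorem}

Condition (b) is a real restriction. Suppose that $\pi$ has root number $-1$ and that $\#\Sigma_\infty$ is even. Then both central values vanish, and the conjecture fails for every nonconstant $\underline\mu$. When $\deg\Sigma$ is odd, either $\pi$ or its twist by the constant quadratic character has root number $-1$. The failure comes from the signs, and the conjecture should be restricted to constant $\underline\mu$.

\subsubsection{Taylor expansions of the factors of the $L$-function}

\begin{theorem}\label{th:GZ}
Let $r\ge r_{\rm an}$ with $r\equiv\#\Sigma_\infty\bmod 2$. Let $A_1,\dots,A_r$ be self-adjoint operators on $W$ that commute with each other and with $\sigma$. Put $A(t)=\sum t_iA_i$. Then
\[
\big(Z_r,(A_1\otimes\dots\otimes A_r)Z_r\big)=(-1)^rC_\pi\,
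\frac{\partial^r}{\partial t_1\cdots\partial t_r}\det\big(e^{A(t)/2}-\phi\, e^{-A(t)/2}\big)\Big|_{t=0}.
\]
\end{theorem}

For example, let $W=\bigoplus W_a$ be an orthogonal decomposition stable under $\phi$ and $\sigma$, and let $\sL=\prod\sL_a$ be the resulting factorization of \eqref{L}. If $\sum r_a=r$, the projection of $Z_r$ to $\bigotimes W_a^{\otimes r_a}$ has self-intersection number
\[
C_\pi(-\log q)^{-r}\prod_a\sL_a^{(r_a)}(\ha).
\]
The eigenspaces of $\sigma$ give the formula of \cite[Theorem 1.3]{YZ2}. The generalized eigenspaces of $\phi+\phi^{-1}$ separate the conjugate pairs of zeros.

\subsection{What's new}

\subsubsection{}
Yun and Zhang announced in \cite[\S1.3.1]{YZ2} that, assuming Theorem \ref{th:coh}, they would prove statements corresponding to (1) and (2) of Theorem \ref{th:main} and to the cases $s=1$ and $r_{\rm an}=3$ of condition (a). Those statements are therefore theirs. We do not know of a published proof. Here they are proved unconditionally and with corrected signs, together with a formula for all the classes and Theorem \ref{th:GZ}.

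The description of special cycles by traces on Clifford modules is due to Liu and Wang \cite{LW} and Wang \cite{Wa}, who use Hecke eigensheaves in an everywhere unramified setting. The linear algebra of Appendix \ref{app} is a variant of theirs. We use no eigensheaves. The Clifford relation is obtained as an identity between cycles under a flop, so the level structure does not affect it.

\subsubsection{}
For legs outside the level and $\Sigma_\infty=\varnothing$, Theorem \ref{th:coh} belongs to the theory of V.~Lafforgue, Lafforgue--Zhu and Xue \cite{La,LZ,Xu}. The argument of Proposition \ref{p:sp} is Xue's. Its use for nearby cycles is due to Salmon \cite{Sa} and Eteve--Xue \cite{EX}. We add a comparison of ranks of monodromy operators as $\Sigma_\infty$ varies. It gives both the multiplicity and the stalks above $\Sigma$, without a trace formula or a compactification.

\subsection{What is not proved}
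The deepest part of the conjecture is condition (a), which is a case of the semisimplicity conjecture for Frobenius. We do not prove it beyond the cases in Theorem \ref{th:conj}. The missing fact is that the nonzero class $Z_s$ is not isotropic, and the Hodge index theorem supplies this only for divisors. Nor do we construct rational points in higher rank; see \cite{LoW} for the problem of relating $\Sht'^r$ to powers of an elliptic surface. This paper completes the cohomological program of \cite[\S1.3.1]{YZ2}, but falls short of these two goals.

\subsection{Notations}
A bar denotes base change to $\ov k$. We fix $\ell\nmid q$ and trivialize Tate twists over $\ov k$. The symbol $\Fr$ denotes the $\ov k$-linear Frobenius, and ${}^\tau\cE$ is the pullback of a family of bundles by the Frobenius of its parameter scheme. For a place $v$ we put $d_v=[k(v):k]$ and $q_v=q^{d_v}$, and $h_v$ is the usual Hecke operator. We write $\flip_i$ for the interchange, without sign, of the tensor factors $i$ and $i+1$. Direct images with compact support are inductive limits over open substacks of finite type.

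\section{Shtukas with Iwahori level structures}

\subsection{The moduli stacks and their $\pi$-parts}
We need to vary $\Sigma_\infty$. For $S\in(\ZZ/2\ZZ)[\Sigma(\ov k)]$ and $r\equiv\deg S\bmod2$, let $\Pi:\Sht^r_S\to\ov X^r$ classify chains
\[
\cE_0\subset\cE_1\subset\dots\subset\cE_r\cong({}^\tau\cE_0)(\ha S).
\]
The $\cE_i$ are rank two bundles with Iwahori structure at $\Sigma$, taken modulo line bundles. The quotient $\cE_i/\cE_{i-1}$ has length one and is supported at the leg $x_i$. The half twist is the Atkin--Lehner involution of \cite[Definition 3.2]{YZ2}. By \cite[Lemmas 3.6 and 3.8]{YZ2}, $\Sht^r_S$ is one of the stacks $\Sht^r_G(\Sigma;\xi)$, with $\Sigma_\infty$ the set of places above which $S$ has odd degree. The results of \cite[\S3]{YZ2} apply to it.

Fix a finite set of places $T\supset\Sigma$. Let $\sH^T$ be the spherical Hecke algebra away from $T$ over $\Ql$, and let $\lambda_\pi$ be its character attached to $\pi$. Let
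\[
\cH^n_{r,S}=(R^{r+n}\Pi_!\Ql)_{\ker\lambda_\pi}
\]
be the localization. The $\pi$-part in Theorem \ref{th:coh} is the case $T=\Sigma$.

\begin{lemma}\label{l:f}
The sheaves $\cH^n_{r,S}$ are constructible. Given finitely many pairs $(r,S)$, there is $f\in\sH^T$ with $\lambda_\pi(f)=1$ such that $\cH^n_{r,S}=(R^{r+n}\Pi_!\Ql)[f^{-1}]$ for these pairs and all $n$.
\end{lemma}
\begin{proof}
Since $\pi$ is cuspidal, the Eisenstein ideal of $\sH^T$ contains an element $f_0$ with $\lambda_\pi(f_0)=1$. By \cite[Lemmas 3.33 and 3.36]{YZ2}, $f_0$ has constructible image on each ind-perverse cohomology sheaf of $R\Pi_!\Ql$. So these become constructible after inverting $f_0$. By the perverse spectral sequence, so do the ordinary cohomology sheaves. On them $\sH^T$ now acts through a finite-dimensional algebra. Multiply $f_0$ by an element that acts as the idempotent of $\lambda_\pi$.
\end{proof}

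Over legs that avoid the places involved in $f$, the operator $f$ is a combination of finite \'etale correspondences that change the bundles only at those places. There it commutes with all the constructions below. We remove these places from the curve whenever necessary.

\subsection{Fusion and partial Frobenius}\label{ss:fusion}
We recall the standard structures of \cite[\S\S2--5]{La} in explicit form. In this subsection the legs lie in $U$. Modifications at such legs commute with half twists, so $S$ plays no role.

\subsubsection{Fusion}
For $1\le i<r$, let $m_i$ be the proper map that forgets $\cE_i$ and remembers the legs. It is an isomorphism outside
\[
E_i=\{x_i=x_{i+1},\ \cE_{i+1}=\cE_{i-1}(x_i)\},
\]
which is a $\PP^1$-bundle over $\Sht^{r-2}_S\times\ov U$. \'Etale locally, $m_i$ is the product of a smooth scheme with a small resolution of a three-dimensional node, namely Grothendieck's resolution for $\mathfrak{sl}_2$. Making the two modifications in the opposite order gives the other small resolution.

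The graph of this flop is the blow-up of $E_i$. It defines an isomorphism $s_i$ of the sheaves $\cH^n_{r,S}$ that covers the transposition of $x_i$ and $x_{i+1}$. The correspondence $E_i$ defines maps
\[
c_i:\cH^n_{r-2,S}\boxtimes\Ql\longrightarrow\cH^n_{r,S}|_{x_i=x_{i+1}},\qquad
a_i:\cH^n_{r,S}|_{x_i=x_{i+1}}\longrightarrow\cH^n_{r-2,S}\boxtimes\Ql .
\]
They satisfy
\begin{equation}\label{TL}
a_ic_i=-2,\qquad s_i|_{x_i=x_{i+1}}=1+c_ia_i,\qquad a_ic_{i+1}|_{x_i=x_{i+1}=x_{i+2}}=1 .
\end{equation}
The first two relations express that $E_i$ is a family of $(-2)$-curves in the divisor $x_i=x_{i+1}$, and that the flop acts by the corresponding reflection. The third holds because $E_i$ and $E_{i+1}$ meet transversally over the triple diagonal, along the identity correspondence. These maps and relations are pulled back from maps and relations between complexes on the Hecke stacks.

\subsubsection{Partial Frobenius}
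The map
\[
\Phi:(\cE_0,\dots,\cE_r)\longmapsto\big(\cE_1,\dots,\cE_r,({}^\tau\cE_1)(\ha S)\big)
\]
is a universal homeomorphism of degree $q^2$. It covers $(x_1,\dots,x_r)\mapsto(x_2,\dots,x_r,\Fr x_1)$. Together with the $s_i$, it gives commuting isomorphisms $F_i:\Fr_i^*\cH^n_{r,S}\cong\cH^n_{r,S}$.

We use Drinfeld's lemma for Weil sheaves \cite{HRS}. \emph{A constructible $\Ql$-sheaf on a power of a curve over $\ov k$, equipped with commuting partial Frobenius isomorphisms, is lisse on $\ov\Omega^r$ for some dense open $\Omega$ defined over $k$. There it comes from a representation of $\mathrm{Weil}(\Omega)^r$.}

\subsection{The generic fiber}

\begin{prop}\label{p:gen}
There are finite-dimensional spaces $M^n_S$, independent of $r$, such that
\[
\cH^n_{r,S}|_{\ov\Omega^r}\cong M^n_S\otimes\rho^{\boxtimes r}
\]
for a dense open $\Omega$ depending on $r$. Under this isomorphism $s_i=1\otimes\flip_i$, and $c_i$ is an isomorphism onto the summand defined by $\wedge^2\rho\subset\rho\otimes\rho$. Every irreducible constituent for $\mathrm{Weil}(\Omega)^r$ is $\rho^{\boxtimes r}$.
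\end{prop}
\begin{proof}
Choose $\Omega$ by Lemma \ref{l:f} and Drinfeld's lemma, and let $v\notin T$ be a place of $\Omega$. Suppose that $x_i$ lies above $v$ and the other legs do not. The fiber of the correspondence $h_v$ then has two reduced branches. They are the graph of the $d_v$-th power of the $i$-th partial Frobenius, and its transpose. This gives the congruence relation
\[
F_i^{2d_v}-h_vF_i^{d_v}+q_v=0 .
\]
It is \cite[Proposition 7.1]{La}, whose proof is local at $v$ and is unaffected by $S$.

Filter the sheaf by the powers of $\ker\lambda_\pi$. On any irreducible constituent for the $i$-th Weil group, $\Fr_v$ is killed by the characteristic polynomial of $\rho(\Fr_v)$. Its eigenvalues are therefore $\ell$-adic units, so the constituent extends to $\pi_1(\Omega)$. By Chebotarev's theorem the relation holds for all group elements. A representation satisfying the characteristic polynomials of an irreducible two-dimensional representation is a sum of copies of it \cite{BLR}. So the constituent is $\rho$.

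Each of the $r$ Weil actions is thus pure, hence geometrically semisimple \cite[3.4.1]{De}. We obtain $\cH^n_{r,S}\cong M_r\otimes\rho^{\boxtimes r}$ on $\ov\Omega^r$ for some vector space $M_r$.

By Schur's lemma, $s_i=t_i\otimes\flip_i$ with $t_i\in\mathrm{GL}(M_r)$. On the diagonal, $a_i$ kills the summand defined by $\Sym^2\rho$. Indeed its target is constant in the variable $x_i$, and $\Sym^2\rho$ has no geometric coinvariants. The second relation in \eqref{TL} now gives $t_i=1$. It then gives $c_ia_i=-2$ on the summand defined by $\wedge^2\rho$. Since also $a_ic_i=-2$, the map $c_i$ is an isomorphism onto that summand. In particular $M_{r-2}\cong M_r$.
\end{proof}

\subsection{Specialization}

\subsubsection{Nearby cycles}
Let $\widetilde X$ be the normalization of $X$ in an algebraic closure of $F$, with generic point $\zeta$. Let $o$ be a closed point of $\widetilde X$ above $T$, let $x\in X(\ov k)$ be its image, and put $D=\Spec\mathcal O_{\widetilde X,o}$.

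We use \cite[Theorem 1.7]{HS}. \emph{For a separated finitely presented scheme over an absolutely integrally closed valuation ring, restriction is an equivalence from universally locally acyclic (ULA) complexes to constructible complexes on the generic fiber. Its inverse is the direct image.} We apply this on smooth charts of stacks.

Let $\Hk^1$ be the stack of one modification. Let $\cZ$ be the complex on $\Hk^1\times_XD$ that is the direct image of $\Ql$ from the generic fiber. It is pulled back from the local Hecke stack. It is ULA over $\Bun_G(\Sigma)\times D$ for either projection, since these projections are locally trivial fibrations over $\Bun_G(\Sigma)$. Its fiber $\Psi$ at $o$ is the complex of nearby cycles.

If $x\notin\Sigma(\ov k)$, then $\Psi=\Ql$. If $x\in\Sigma(\ov k)$, then $\Hk^1$ has the local equation $uv=t$, by the proof of \cite[Proposition 3.4]{YZ2}. Its special fiber has two components. They meet where the modification is the half twist at $x$. Writing $\delta$ for the constant sheaf on that locus, we have a triangle
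\begin{equation}\label{tri}
\Ql\longrightarrow\Psi\xrightarrow{\ \rm can\ }\delta[-1]\longrightarrow .
\end{equation}
For $\iota$ in the inertia group, the endomorphism $\iota-1$ of $\Psi$ factors through can, by the variation map.

\subsubsection{}
Choose such points $o_1,\dots,o_r$, with schemes $D_1,\dots,D_r$. On the base change of $\Sht^r_S$ to $D_1\times\dots\times D_r$, take the tensor product of the $r$ pullbacks of $\cZ$. Let $\widetilde\cH_{r,S}$ be the direct sum of the cohomology sheaves of its image under $R\Pi_!$, localized at $\ker\lambda_\pi$. All of $\sH^T$ acts here by finite \'etale correspondences.

\begin{prop}\label{p:sp}
All specialization maps between geometric stalks of $\widetilde\cH_{r,S}$ are isomorphisms.
\end{prop}
\begin{proof}
Call a product of points, one from each $D_i$, a \emph{face}. We first show that $\widetilde\cH_{r,S}$ is constant on every face.

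Let $J$ be the set of generic coordinates of the face. The restriction is pulled back from a sheaf on $(\ov X-T)^J$, formed with a factor $\Psi$ at each leg outside $J$. By \eqref{tri}, this sheaf is built by finitely many long exact sequences from restrictions of sheaves $\cH^n_{r',S'}$. Here a factor $\delta$ at $x$ removes one leg and replaces $S$ by $S+x$. Hence the sheaf is constructible, by Lemma \ref{l:f}.

Modifications at the legs in $J$ commute with those above $T$ and do not change their local data. So the sheaf has partial Frobenius isomorphisms in the variables $J$, as in \S\ref{ss:fusion}. By Drinfeld's lemma its generic geometric monodromy factors through $\pi_1(\ov\Omega)^J$. Its pullback to $\zeta^J$ is therefore constant.

The closure of a face is a limit of smooth $\ov k$-schemes, and it and its strict localizations are irreducible. Let $P,Q$ be faces with $P$ in the closure of $Q$. It follows that the specialization map from the value on $P$ to the value on $Q$ is independent of all choices. These maps, which we denote by sp, are transitive. They can be computed on any partial diagonal that meets both faces.

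It suffices to treat a specialization in one coordinate $i$. Fix the faces of the other coordinates, and write $H(z)$ for the value at $z\in\{o_i,\zeta\}$. Replace the $i$-th leg by three consecutive legs, all in $D_i$, and write $H(z,z',z'')$ for the corresponding values.

On a Hecke stack with coinciding legs, the tensor product of the copies of $\cZ$ is ULA over $D_i$. So are its direct images under the proper maps that forget intermediate bundles. By \cite{HS}, the maps $c_{i+1},a_i$ and the last relation of \eqref{TL} extend over $D_i$. They give maps
\[
c:H(z)\to H(z,z',z'),\qquad a:H(z',z',z)\to H(z),
\]
which commute with sp and satisfy $ac=1$ when $z=z'$. Consider
\[
\alpha:H(\zeta)\xrightarrow{\ c\ }H(\zeta,o_i,o_i)\xrightarrow{\rm sp}H(\zeta,\zeta,o_i)\xrightarrow{\ a\ }H(o_i).
\]
Then $\alpha\circ\mathrm{sp}$ is the composite $ac$ through $H(o_i,o_i,o_i)$, and $\mathrm{sp}\circ\alpha$ is the composite $ac$ through $H(\zeta,\zeta,\zeta)$. Both are the identity.
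\end{proof}

\subsection{Proof of Theorem \ref{th:coh}}

\subsubsection{The multiplicity}
Take $r\ge1$. Put one leg at $x\in\Sigma(\ov k)$ and keep the others generic. By Propositions \ref{p:gen} and \ref{p:sp}, the stalk of $\widetilde\cH_{r,S}$ in degree $r+n$ is $M^n_S\otimes\rho^{\otimes r}$. Inertia at $x$ acts on the corresponding factor $\rho$.

Choose $\iota$ acting nontrivially on $\rho$. Then $\iota-1$ has rank $2^{r-1}\dim M^n_S$ on this stalk. By \eqref{tri} it factors through the generic stalk of $\cH^n_{r-1,S+x}$, which has dimension $2^{r-1}\dim M^n_{S+x}$. Hence
\[
\dim M^n_S\le\dim M^n_{S+x}.
\]
Since $S+2x=S$, equality holds. So $\dim M^n_S$ is independent of $S$.

Now take $S=0$ and $r=0$. The cohomology is the space of compactly supported automorphic functions of Iwahori level $\Sigma$, in degree $0$. The Eisenstein ideal kills their constant terms. Their localization is therefore that of the cusp forms, and it is a line by strong multiplicity one. Thus, for every $S$,
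\begin{equation}\label{mult}
\dim M^0_S=1,\qquad M^n_S=0\quad(n\ne0).
\end{equation}

\subsubsection{The stalks}
Let $(x_1,\dots,x_r)$ be a geometric point each of whose coordinates is generic or lies above $T$. Let $I$ be the set of $i$ with $x_i\in\Sigma(\ov k)$. By \eqref{tri}, the constant sheaf on the fiber of $\Pi$ is the total fiber of the cube
\[
\bigotimes_{i\in I}\big(\Psi_i\longrightarrow\delta_i[-1]\big).
\]
For $J\subset I$, let $H_J$ be the localized compactly supported cohomology of the vertex that has $\delta_i[-1]$ exactly for $i\in J$. Apply Proposition \ref{p:sp} with $r-\#J$ legs and twist $S+\sum_{i\in J}x_i$. With \eqref{mult}, it shows that $H_J$ lies in degree $r$ and has dimension $2^{r-\#J}$. Moreover $H_\varnothing=\rho^{\otimes r}$.

Choose inertia elements $\iota_i$ at $x_i$ acting nontrivially on $\rho$. The operator $\prod_{i\in J}(\iota_i-1)$ on $H_\varnothing$ has rank $2^{r-\#J}$, and it factors through $H_\varnothing\to H_J$. This map is therefore surjective, with the same kernel as the operator. So the cube $(H_J)$ is
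\[
\bigotimes_{i\in I}\big(\rho\longrightarrow\rho/\rho^{\iota_i}\big)\otimes\bigotimes_{i\notin I}\rho .
\]
It follows that the stalk of $\cH^n_{r,S}$ vanishes for $n\ne0$. For $n=0$, specialization identifies it with
\[
\bigotimes_{i\in I}\rho^{\iota_i}\otimes\bigotimes_{i\notin I}\rho\ \subset\ \rho^{\otimes r},
\]
which is the stalk of $(j_*\rho)^{\boxtimes r}$.

The localization for $\sH^\Sigma$ is a direct summand of that for $\sH^T$. By \eqref{mult} they have the same generic rank, so they have the same stalk at the point just considered. Every geometric point is covered by some choice of $T$. Hence $(R^r\Pi_!\Ql)_\pi$ is the direct image of its restriction to $\ov\Omega^r$, which is $(j_*\rho)^{\boxtimes r}$, and the other cohomology sheaves vanish. Uniqueness is Schur's lemma.

Finally, $\nu^*j_*\rho$ has cohomology only in degree one. The Leray spectral sequence and the K\"unneth formula give $V_r\cong W^{\otimes r}$. Here localization agrees with taking the generalized eigenspace, by \cite[Theorem 1.1]{YZ2}.\qed

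\medskip
By \eqref{mult} and Proposition \ref{p:gen}, the isomorphism carries $F_i$ to the Frobenius structure of the $i$-th factor, and $s_i$ to $\flip_i$.

\section{The Heegner--Drinfeld cycles}

\subsection{The cycles}
We return to the $S$ determined by $\xi$. Let $\cT^r$ be the stack of torus Shtukas of \cite[\S4]{YZ2} with $\underline\mu=(1,\dots,1)$. It classifies chains of line bundles on $X'$,
\[
\cL_i=\cL_{i-1}(x'_i),\qquad \cL_r\cong({}^\tau\cL_0)(\mu_\infty\cdot\xi),
\]
modulo line bundles from $X$. Here $\mu_\infty$ is part of the fixed data at $\Sigma$. This stack is proper and \'etale over $\ov X'^r$. The map $\theta:\cT^r\to\Sht'^r$ is given by $\cE_i=\nu_*\cL_i$, and $Z_r$ is the $\pi$-component of $\theta_*[\cT^r]$.

Let $\omega\in\Sym^2W$ be the inverse of the form $B$. For $Y\in W^{\otimes(r-2)}$, write $\omega_i(Y)\in W^{\otimes r}$ for the result of inserting $\omega$ in the positions $i,i+1$.

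\subsection{Two relations}

\begin{prop}\label{p:rel}
The isomorphisms $V_r\cong W^{\otimes r}$ can be scaled so that
\begin{equation}\label{cliff}
Z_r+\flip_i(Z_r)=2\,\omega_i(Z_{r-2})\qquad(1\le i<r).
\end{equation}
For $r\geq1$, the class $Z_r$ is fixed by
\begin{equation}\label{cyc}
u_1\otimes\dots\otimes u_r\longmapsto(-1)^{r-1}\phi(u_r)\otimes u_1\otimes\dots\otimes u_{r-1}.
\end{equation}
\end{prop}
\begin{proof}
Choose $f$ as in Lemma \ref{l:f} for $r$ and $r-2$. Let $\Omega\subset X$ be the complement of $\Sigma$, $R$ and the places involved in $f$, and let $\Omega'=\nu^{-1}(\Omega)$. Then
\[
H^{2r}(\ov\Omega'^r,R\Pi_!\Ql)[f^{-1}]=H^1(\ov\Omega',\nu^*\rho)^{\otimes r}.
\]
The space $W^{\otimes r}$ injects into this group, and a codimension $r$ cycle proper over $\ov\Omega'^r$ has a class in it. We may therefore work over $\ov\Omega'^r$.

\emph{The flop.} The sheaf $\nu_*(\cL_{i+1}/\cL_{i-1})$ fails to be cyclic exactly when $x'_{i+1}=\sigma x'_i$. Thus the preimage of $E_i$ in $\cT^r$ is the smooth divisor
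\[
\cT_0=\{x'_{i+1}=\sigma x'_i\}\cong\cT^{r-2}\times\ov\Omega'.
\]
Locally $E_i=\{u=v=0\}$, where $u$ is an equation of $x_i=x_{i+1}$. Since $\cT^r$ is \'etale over $\ov\Omega^r$, the function $u$ is a reduced equation of $\cT_0$. So $v=uh$ on $\cT^r$ near $\cT_0$, for some function $h$.

The blow-up of $E_i$ is $\{uy_1=vy_0\}$, and its pullback to $\cT^r$ is $\{u(y_1-hy_0)=0\}$. This has two reduced components of the expected dimension. One is a copy of $\cT^r$, and the other is a $\PP^1$-bundle over $\cT_0$.

Now push forward by the other projection of the flop. On the first component this replaces $\cL_{i-1}(x'_i)$ by $\cL_{i-1}(x'_{i+1})$ and interchanges the two legs, which is an automorphism of $\cT^r$. Each fiber of the second component maps isomorphically to a fiber of $E_i$. Therefore
\[
s_i\,\theta_*[\cT^r]=\theta_*[\cT^r]+c_i^\sigma\,\theta_*[\cT^{r-2}],
\]
where $c_i^\sigma$ is $c_i$ followed by the Gysin map of $\{x'_{i+1}=\sigma x'_i\}$.

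By Proposition \ref{p:gen} and the Koszul sign rule, $s_i$ acts on cohomology as $-\flip_i$. The map $c_i$ inserts a nonzero section of $\wedge^2\rho$. That section is independent of $i$, because moving a third leg past the pair carries $c_i$ to $c_{i+1}$. This can be checked where the third leg is disjoint from the pair.

Under Poincar\'e duality, the Gysin image of the section is a nonzero multiple of
\[
H^1_c(\ov\Omega',\nu^*\rho)\longrightarrow H^1(\ov\Omega',\nu^*\rho)\xrightarrow{\ \sigma\ }H^1(\ov\Omega',\nu^*\rho).
\]
The first map has image $W$, so this tensor is a nonzero multiple of $\omega$. We get \eqref{cliff} with $2$ replaced by a nonzero constant that depends only on $r$. Rescaling the isomorphisms by induction on $r$ makes the constant $2$.

\emph{The partial Frobenius.} By \cite[Lemma 4.7]{YZ2}, $\theta$ intertwines $\Phi$ with the map
\[
(\cL_0,\dots,\cL_r)\longmapsto\big(\cL_1,\dots,\cL_r,({}^\tau\cL_1)(\mu_\infty\cdot\xi)\big).
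\]
This is a universal homeomorphism of $\cT^r$. It has degree $q$, since $\cT^r$ is \'etale over $\ov X'^r$. Hence $\Phi_*Z_r=qZ_r$. As $\Phi^*\Phi_*=q^2$, we get $\Phi^*Z_r=qZ_r$. By the compatibility with $F_i$ and $s_i$, the operator $q^{-1}\Phi^*$ is \eqref{cyc}.
\end{proof}

\subsection{The case of one leg}

\begin{prop}\label{p:hodge}
Suppose that $\#\Sigma_\infty$ is odd. If $Z_1\ne0$, then $(Z_1,Z_1)\ne0$.
\end{prop}
\begin{proof}
Let $N$ be the $\QQ$-space of classes of proper $1$-cycles on $\Sht'^1$ that have degree zero on each component of the geometric generic fiber. We claim that the intersection form on $N$ is negative semidefinite, and that an isotropic $y\in N$ has zero component in $V_1$.

Take an open substack of finite type that supports $y$ and a basis of $V_1$. Cover each of its components properly and generically finitely by an open subset of a smooth projective surface $Y$ fibered over $\ov X'$. The pullback of $y$ to $Y$ is orthogonal to the fiber class. By the Hodge index theorem its square is $\le0$. If equality holds, it is numerically, hence homologically, a multiple of the fiber class.

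Since $(R^2\Pi_!\Ql)_\pi=0$, every class in $V_1$ pairs to zero with these fibers. An isotropic $y$ is thus orthogonal to $V_1$. The pairing on $V_1$ is perfect \cite[(1.3)]{YZ2}, and the claim follows.

Choose a Hecke operator $h$ with rational coefficients and $\lambda_\pi(h)\ne0$ such that $y=h\,\theta_*[\cT^1]$ lies in $N$. This is possible because $(R^2\Pi_!\Ql)_\pi=0$. We may also take $h$ in the Eisenstein ideal, so that it has finite rank on cohomology \cite[Corollary 3.38]{YZ2}.

Let $\ov N$ be the rational Hecke module generated by $y$, modulo the radical of the form. It is negative definite. It is finite-dimensional, because its Gram matrices have bounded rank. The Hecke operators are self-adjoint, so $\ov N$ is a semisimple cyclic module. Hence $\ov N\otimes\Ql$ is an orthogonal sum of eigenlines with distinct characters, none of them isotropic.

By the claim there is a Hecke-equivariant map $\ov N\otimes\Ql\to V_1$. It sends $y$ to $\lambda_\pi(h)Z_1\ne0$. So the $\pi$-component of $y$ is nonzero, and its square $\lambda_\pi(h)^2(Z_1,Z_1)$ is nonzero.
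\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{th:main}}
Define a functional $z$ on the tensor algebra of $W$ by
\[
z(w_1\otimes\dots\otimes w_r)=B^{\otimes r}(Z_r,w_1\otimes\dots\otimes w_r)
\]
for $r\equiv\#\Sigma_\infty\bmod2$, and by zero in the other degrees. By \eqref{cliff} it factors through $C(W)$. By \eqref{cyc} it is a twisted trace in the sense of Appendix \ref{app}. It is nonzero, by \eqref{YZ} with $r=r_{\rm an}$.

Lemma \ref{l:trace} now gives the formula after a common rescaling. It also gives the parity of $s$ and parts (1) and (2). Part (3) follows from \eqref{cliff} by induction on $r$, since $\omega\ne0$.\qed

\subsection{Proof of Theorem \ref{th:conj}}
Let $r=r_{\rm an}$. By \eqref{YZ}, $Z_r^{\underline\mu}\ne0$. If $s<r$, then $\wedge^r\Sel=0$, so (a) is necessary.

Assume (a). Choose a basis $e_1,\dots,e_r$ of $\Sel$ with $\sigma e_a=\epsilon_ae_a$. By Theorem \ref{th:main}, up to a nonzero scalar,
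\[
Z_r^{\underline\mu}=\sum_{\tau\in S_r}\mathrm{sgn}(\tau)\Big(\prod_{i:\,\mu_i=-1}\epsilon_{\tau(i)}\Big)\,e_{\tau(1)}\otimes\dots\otimes e_{\tau(r)} .
\]
This is alternating exactly when the product in parentheses is independent of $\tau$. That happens exactly when $\underline\mu$ is constant or all the $\epsilon_a$ are equal. The sign $+1$ occurs if and only if $L(\pi,\ha)=0$, and the sign $-1$ occurs if and only if $L(\pi\otimes\eta,\ha)=0$. This proves the first assertion.

Since $s\le r_{\rm an}$, formula \eqref{YZ} shows that (a) is equivalent to $(Z_s,Z_s)\ne0$. Condition (a) is clear for $s=0$. For $s=1$ it follows from Theorem \ref{th:main}(2) and Proposition \ref{p:hodge}. If $r_{\rm an}\le3$ and $s<r_{\rm an}$, then $s\le1$ by parity, which is a contradiction.

Finally, suppose that both $L$-functions vanish to order at most $2$. In each eigenspace of $\sigma$, the generalized $1$-eigenspace of $\phi$ is then a nondegenerate quadratic space of dimension at most $2$. Such a space has no nontrivial unipotent isometry.\qed

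\subsection{Proof of Theorem \ref{th:GZ}}
We may assume $W\ne0$. For $\Omega'$ as in the proof of Proposition \ref{p:rel}, every class in $V_r$ comes from $H^1_c(\ov\Omega',\nu^*\rho)^{\otimes r}$. On that space the intersection pairing is induced by the fiberwise pairing on $\rho^{\boxtimes r}$. By Schur's lemma it is a scalar multiple of $\langle\ ,\ \rangle^{\otimes r}$.

The functional $z\circ\sigma$ is again a twisted trace, so $\sigma^{\otimes r}Z_r=\pm Z_r$ by Lemma \ref{l:trace}. The left side of the theorem is therefore a constant multiple of $B^{\otimes r}(Z_r,(A_1\otimes\dots\otimes A_r)Z_r)$. By Lemma \ref{l:det}, the theorem holds with $(-1)^rC_\pi$ replaced by a constant $\kappa_r$ independent of the $A_i$.

Take all $A_i=1$. By \eqref{L}, the derivative equals $(\log q)^{-r}\sL^{(r)}(\pi_{F'},\ha)$. This is nonzero for $r\ge r_{\rm an}$ with $r\equiv r_{\rm an}\bmod2$, by the super-positivity theorem \cite[Theorem B.2]{YZ1}. Comparison with \eqref{YZ} gives $\kappa_r=(-1)^rC_\pi$.\qed

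\appendix
\section{Twisted traces on Clifford algebras}\label{app}

Let $(W,B)$ be a nondegenerate quadratic space over $\Ql$, and let $\phi$ be an isometry, not assumed semisimple. Put $\Sel=\ker(\phi-1)$ and $s=\dim\Sel$. A \emph{twisted trace} is a functional $z$ on $C(W)$ such that
\begin{equation}\label{tw}
z(wa)=(-1)^{|a|}z\big(a\,\phi^{-1}(w)\big)\qquad\text{for $w\in W$ and homogeneous $a\in C(W)$.}
\end{equation}
Let $z_r\in W^{\otimes r}$ correspond under $B$ to the form $z(w_1\cdots w_r)$.

\begin{lemma}\label{l:trace}
The twisted traces form a line, spanned by $a\mapsto\int a\gamma$. If $z\ne0$, then $z_r=0$ for $r<s$, and $z_s$ is a basis of $\wedge^s\Sel$.
\end{lemma}
\begin{proof}
For $a=w_1\cdots w_m$ we have
\begin{equation}\label{comm}
wa-(-1)^maw=2\sum_{i=1}^m(-1)^{i-1}B(w,w_i)\,w_1\cdots\widehat{w_i}\cdots w_m .
\end{equation}
So $\int$ vanishes on these supercommutators. Hence $a\mapsto\int a\gamma$ satisfies \eqref{tw}, and it is nonzero because $\gamma$ is a unit.

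Let $z\ne0$ be a twisted trace, and let $r$ be minimal with $z_r\ne0$. The Clifford relation shows that $z_r$ is alternating. Then \eqref{tw} shows that $z(w_1\cdots w_r)=0$ for $w_1\in(1-\phi^{-1})W=\Sel^\perp$. Thus $z_r\in\wedge^r\Sel$.

For $w\in\Sel$, apply $z$ to \eqref{comm} with $m=r+1$. The left side gives zero by \eqref{tw}, so $w\wedge z_r=0$. A nonzero element of $\wedge^r\Sel$ killed by every $w\wedge(-)$ has top degree. Hence $r=s$.

In particular, $z\mapsto z_s$ embeds the space of twisted traces in the line $\wedge^s\Sel$.
\end{proof}

\begin{lemma}\label{l:det}
Let $z$ be a nonzero twisted trace. For each $r$ there is a constant $b_r$ such that, for all commuting $B$-self-adjoint operators $A_1,\dots,A_r$,
\[
B^{\otimes r}\big(z_r,(A_1\otimes\dots\otimes A_r)z_r\big)=b_r\,\frac{\partial^r}{\partial t_1\cdots\partial t_r}\det\big(e^{A(t)/2}-\phi\,e^{-A(t)/2}\big)\Big|_{t=0}.
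\]
\end{lemma}
\begin{proof}
On $\wedge W$, let $\varepsilon_w$ be exterior multiplication by $w$, and let $\iota_w$ be contraction with $B(w,-)$. The operators
\[
L_w=\varepsilon_w+\iota_w,\qquad R_w=\sqrt{-1}\,(\varepsilon_w-\iota_w)
\]
define two supercommuting actions $L,R$ of $C(W)$, which generate $\mathrm{End}(\wedge W)$. The bilinear form $\str(L_aR_b\circ\wedge\phi^{-1})$ on $C(W)$ is therefore nonzero. By the cyclicity of the supertrace, it satisfies \eqref{tw} in each variable. By Lemma \ref{l:trace} it is a nonzero multiple of $z(a)z(b)$.

Let $(e_\alpha)$ be an orthonormal basis of $W$. For a self-adjoint $A$, let $d(A)$ be the induced derivation of $\wedge W$. Then
\[
\sum_\alpha L_{e_\alpha}R_{Ae_\alpha}=2\sqrt{-1}\,\big(\ha\tr A-d(A)\big).
\]
Multiply these identities for $A_1,\dots,A_r$, and move all the $L$'s to the left. This introduces a sign that depends only on $r$. So the left side of the lemma is a constant multiple of
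\[
\str\Big(\prod_{i=1}^r\big(\ha\tr A_i-d(A_i)\big)\circ\wedge\phi^{-1}\Big)
=\frac{\partial^r}{\partial t_1\cdots\partial t_r}\Big(e^{\tr A(t)/2}\det\big(1-e^{-A(t)}\phi^{-1}\big)\Big)\Big|_{t=0}.
\]
Taking adjoints replaces $e^{-A(t)}\phi^{-1}$ by $\phi\,e^{-A(t)}$, which gives the formula.
\end{proof}

\end{document}
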